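\documentclass[11pt,letterpaper]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}

\title[Groups of mapping classes and finite quotient actions]{Groups of mapping classes are uniformly almost determined by their finite quotient actions}
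\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be a compact connected orientable surface with $\chi(S)<0$, and let $\Gamma$ be any group. Two homomorphisms $\Gamma\to\Mod(S)$ are called procongruently conjugate if they become conjugate in the outer automorphism group of the profinite completion of $\pi_1(S)$. We classify homomorphisms up to this relation. It follows that a procongruent conjugacy class contains at most $C^{|\chi(S)|}$ conjugacy classes, for an absolute constant $C$, and examples show that exponential growth occurs. For $\Gamma=\Z$, Liu had proved finiteness, with a bound depending on the mapping class. If the image contains two independent pseudo-Anosov classes, then every profinite conjugator comes from a homeomorphism. For a single mapping class of a closed surface of genus $g$ the bound drops to $2g$, which is attained when $2g+1$ is prime. The proofs use Xu's recent rigidity theorem for hyperbolic $3$--manifolds.
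\end{abstract}

\maketitle

\section{Introduction}

Much of the topology of a compact orientable $3$--manifold with empty or toral boundary can be read from the finite quotients of its fundamental group. They detect the geometry and the JSJ decomposition \cite{WZ17,WZ19}, and they determine the group up to finitely many possibilities among such manifolds \cite{Liu_hyp,Xu24}. Xu has recently shown that they distinguish any two finite-volume hyperbolic $3$--manifolds \cite{Xu26}.

These finiteness results were preceded by a theorem about surfaces. Let $S$ be a compact connected orientable surface with fundamental group $\pi$, and let $\Mod(S)$ be its group of orientation-preserving mapping classes. Liu calls two mapping classes \emph{procongruently conjugate} if they are conjugate in $\Out(\wh\pi)$. He proves that each procongruent conjugacy class is a finite union of conjugacy classes \cite[Theorem 1.2]{Liu}. His argument bounds the dilatation and the twisting on such a class, so the number that it produces depends on the mapping class.

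A mapping class is the monodromy of a surface bundle over the circle. Over a general base, the monodromy is a homomorphism $\rho\colon\Gamma\to\Mod(S)$. We call two such homomorphisms \emph{procongruently conjugate} if a single element of $\Out(\wh\pi)$ conjugates one to the other. By compactness, this means that they are conjugate in $\Out(\pi/K_n)$ for every $n$, where $K_n$ is the intersection of the subgroups of index at most $n$.

\begin{question}\label{question}
When are two homomorphisms $\Gamma\to\Mod(S)$ procongruently conjugate? How many conjugacy classes can one procongruent conjugacy class contain?
\end{question}

Knowing the conjugacy class of each generator usually leaves infinitely many possibilities for a homomorphism, so even finiteness does not follow formally from the case $\Gamma=\Z$. Our main theorem gives a bound that depends neither on $\Gamma$ nor on the homomorphism.

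\begin{theorem}\label{main_bound}
There is an absolute constant $C$ with the following property. For every compact connected orientable surface $S$ with $\chi(S)<0$ and every group $\Gamma$, each procongruent conjugacy class of homomorphisms $\Gamma\to\Mod(S)$ is a union of at most $C^{|\chi(S)|}$ conjugacy classes under $\Mod(S)$.

No subexponential bound holds, even if $S$ is required to be closed, and even if instead $\Gamma$ is required to be $\Z$.
\end{theorem}

We do not determine the best value of $C$. On the torus, finiteness holds for every $\Gamma$ but there is no uniform bound (Remark \ref{torus}).

The bound comes from a complete answer to the first half of Question \ref{question}. The canonical reduction system of $\rho(\Gamma)$ cuts $S$ into pieces. A piece is \emph{periodic} if its stabilizer acts on it through a finite group. The rest of the surface, including annuli around the reduction curves, is the \emph{active part}.

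\begin{theorem}\label{main_classification}
Let $S$ and $\Gamma$ be as above. Two homomorphisms $\rho,\rho'\colon\Gamma\to\Mod(S)$ are procongruently conjugate if and only if, up to a homeomorphism of either orientation, $\rho'$ arises from $\rho$ as follows. The active part is kept. Each periodic piece $Q$, with finite group $G$, is replaced equivariantly by a $G$--surface $Q'$ of the same Euler characteristic, subject to these conditions:
\begin{itemize}
\item If $Q$ meets $\partial S$, then so does $Q'$, and the points with nontrivial stabilizer in $Q$ and in $Q'$ form isomorphic $G$--sets.
\item If $Q$ misses $\partial S$ and $Q\neq S$, then $Q'$ is cobordant to $Q$ relative to the boundary.
\item If $Q=S$ is closed, then $Q'$ is cobordant to a Galois conjugate of $Q$.
\end{itemize}
\end{theorem}

Being cobordant means that the rotation data agree and that a class in $H_2(G;\Z)$ vanishes (Definition \ref{cobordant}). The formal statement is Theorem \ref{classification}. In particular, a homomorphism without periodic pieces is determined up to conjugacy in the extended mapping class group $\Mod^\pm(S)$. For irreducible groups that are not virtually cyclic, one can say the same of the conjugator itself.

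\begin{theorem}\label{main_irreducible}
Let $S$ be as above, and let $H\leq\Mod(S)$ contain two independent pseudo-Anosov classes. If $\alpha\in\Out(\wh\pi)$ and $\alpha H\alpha^{-1}\subset\Mod(S)$, then $\alpha\in\Mod^\pm(S)$.
\end{theorem}

For a single mapping class of a closed surface, the classification is explicit.

\begin{corollary}\label{main_cyclic}
Let $S$ be closed of genus $g\geq2$, and let $f,f'\in\Mod(S)$. If $f$ has infinite order, then $f'$ is procongruently conjugate to $f$ if and only if they are conjugate in $\Mod^\pm(S)$. If $f$ has finite order, then this happens if and only if $f'$ is conjugate to a generator of $\langle f\rangle$. Each procongruent conjugacy class in $\Mod(S)$ contains at most $2g$ conjugacy classes, and this number is attained whenever $2g+1$ is prime.
\end{corollary}

Several cases with $\Gamma=\Z$ were known. Bridson, Reid and Wilton treated the once-punctured torus \cite{BRW}. Wilkes proved rigidity on closed surfaces when the mapping torus is a non-geometric graph manifold \cite[Theorem C]{Wilkes}. The periodic exceptions are the ones behind Hempel's examples \cite{Hempel}; see also \cite{Wilkes}. Rigidity of a single pseudo-Anosov class is an immediate consequence of Xu's theorem \cite{Xu26}. That theorem, which is at present a preprint, is an essential input here and is stated as Theorem \ref{Xu}.

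The proof of Theorem \ref{main_classification} runs as follows. A profinite conjugator respects the reduction system, by the work of Wilton and Zalesskii. On a piece carrying a pseudo-Anosov class $f$, Xu's theorem says that it is a homeomorphism composed with $f^z$ for some $z\in\wh\Z$. Along the reduction curves it may also involve profinite powers of Dehn twists. The first main step replaces all these exponents by integers, simultaneously for the whole group $\Gamma$ (Theorem \ref{powers}). For this we linearize through nilpotent quotients of $\pi$ and apply Chevalley's congruence theorem. Leininger and McReynolds used similar tools to separate solvable subgroups of $\Mod(S)$ \cite{LM}. The additional observation needed here is that a single nilpotent quotient already detects the relevant centralizer.

The second main step decides when two periodic pieces have isomorphic completions relative to their boundary (Theorem \ref{periodic}). Cobordant actions become equivalent after adding handles, as in the stable classification of finite group actions \cite{Livingston,DT,Samperton}. By the formula of Frobenius, adding a handle is an invertible operation on counts of homomorphisms to a finite group. The handles can therefore be cancelled after profinite completion.

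Section \ref{Sec-actions} sets up the decomposition of an action, and Section \ref{Sec-review} collects the profinite results that we import. The two main steps occupy Sections \ref{Sec-powers} and \ref{Sec-periodic}; the former also contains the proof of Theorem \ref{main_irreducible}. They are combined in Section \ref{Sec-classification}. Section \ref{Sec-bound} proves the upper bound and Corollary \ref{main_cyclic}, and Appendix \ref{Sec-examples} supplies the lower bounds.

\section{Actions and their decompositions}\label{Sec-actions}

This section fixes the setting and recalls how a group of mapping classes cuts up a surface. General references are \cite{FM,Ivanov}.

All surfaces are compact and orientable. Isotopies may move the boundary unless we say otherwise. Homomorphisms of profinite groups are continuous, and a bar over a subgroup denotes its closure. If $S$ is connected and $\chi(S)<0$, then the maps
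\[\Mod^\pm(S)\to\Out(\pi)\to\Out(\wh\pi)\]
are injective \cite{Grossman}, and we regard them as inclusions. The last group is profinite, so $f^z$ makes sense there for $z\in\wh\Z$.

\begin{convention}
Fix a group $\Gamma$. An \emph{action} $(S,\rho)$ consists of a connected surface $S$ with $\chi(S)<0$ and a homomorphism $\rho\colon\Gamma\to\Mod(S)$. We write $\pi=\pi_1(S)$, and we use primes for the objects attached to a second action $(S',\rho')$. A \emph{procongruent conjugacy} is an outer isomorphism $\alpha\colon\wh\pi\to\wh{\pi'}$ such that $\alpha\rho(\gamma)=\rho'(\gamma)\alpha$ for all $\gamma\in\Gamma$.
\end{convention}

Given a multicurve, choose disjoint closed annuli around its components. The closures of the complementary regions are its \emph{pieces}. They have negative Euler characteristic. Write $\sigma(f)$ for the canonical reduction system of a mapping class $f$. Recall that any curve crossing $\sigma(f)$ essentially has infinite orbit under $f$. Call $f$ \emph{pure} if it preserves each oriented curve of $\sigma(f)$ and each boundary circle, and is trivial or pseudo-Anosov on each piece. Every mapping class has a pure positive power.

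A pure element $f\in\rho(\Gamma)$ is \emph{full} if $\sigma(f)$ is invariant under $\rho(\Gamma)$ and if, for each piece $v$ on which $f$ is trivial, the stabilizer $\Gamma_v$ has finite image in $\Mod(v)$. Full elements exist, by Ivanov's reduction theory for subgroups \cite{Ivanov} and the fact that every subgroup contains an element with the same active subsurface \cite{Mangahas}. Positive powers of full elements are full.

Any two full elements $f_1,f_2$ have the same reduction system. Indeed, a curve $c$ of $\sigma(f_2)$ is periodic under $f_1$. If it is not in $\sigma(f_1)$, then it is a nonperipheral curve in a piece on which $f_1$ is trivial. A power of $f_2$ is trivial on that piece, so it fixes a curve crossing $c$, which is impossible.

The \emph{pieces} and \emph{annuli} of the action are those of this common reduction system. A piece $v$ is \emph{periodic} if the image $G_v$ of $\Gamma_v$ in $\Mod(v)$ is finite, and \emph{pseudo-Anosov} otherwise. Put
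\[P=\bigcup_{v\text{ periodic}}v,\qquad A=\ol{S\setminus P},\qquad B=A\cap P,\qquad B_v=B\cap v.\]
The \emph{active part} $A$ is the union of the annuli and the pseudo-Anosov pieces. It is empty exactly when $\rho(\Gamma)$ is finite.

Realize $G_v$ by homeomorphisms for one periodic piece in each orbit \cite{Kerckhoff}, and induce up to $\Gamma$. This gives an action of $\Gamma$ on $P$ by homeomorphisms, which we fix once and for all. Each $\rho(\gamma)$ has a representative that agrees with $\gamma$ on $P$. Denote its restriction to $A$ by $\rho_A(\gamma)$. Since the components of $P$ have negative Euler characteristic, the mapping class group of $A$ relative to $B$ embeds in $\Mod(S)$; compare \cite[Theorem 3.18]{FM}. So $\rho_A(\gamma)$ is well defined up to isotopy relative to $B$.

\section{Review on splittings and mapping tori}\label{Sec-review}

Here we gather what is needed about completed surface groups and about profinite isomorphisms of $3$--manifold groups.

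\subsection{Splittings along multicurves}\label{Subsec-splittings}
Let $S$ be connected with $\chi(S)<0$. Suppose that $c_1,\dots,c_r\in\pi$ represent nontrivial simple closed curves, possibly peripheral, no two of which are isotopic as unoriented curves. They generate a malnormal family of quasiconvex subgroups. By \cite[Corollary 3.4]{WZ17} the closures are again malnormal: for $u\in\wh\pi$,
\begin{equation}\label{malnormal}
u\ol{\langle c_i\rangle}u^{-1}\cap\ol{\langle c_j\rangle}\neq1\quad\Longrightarrow\quad i=j\ \text{ and }\ u\in\ol{\langle c_i\rangle}.
\end{equation}
In particular $\wh\pi$ has trivial center.

A multicurve splits $\pi$ as a graph of groups, with a vertex group $\pi_v$ for each piece and a cyclic edge group $\pi_e$ for each annulus. By subgroup separability \cite{Scott}, their closures are their profinite completions. The group $\wh\pi$ acts on a profinite tree with vertex set $\bigsqcup\wh\pi/\wh\pi_v$ and edge set $\bigsqcup\wh\pi/\wh\pi_e$, and nonempty fixed sets are subtrees \cite[Chapters 4 and 6]{Ribes}. By (\ref{malnormal}), a nontrivial element fixes at most one edge. Hence an edge stabilizer fixes only that edge and its two ends, and a vertex stabilizer fixes only that vertex. It follows that vertex stabilizers are self-normalizing and have trivial centralizers, and that the tree can be recovered from the stabilizers and their inclusions.

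\begin{lemma}\label{twists}
If $\theta\in\Aut(\wh\pi)$ agrees on each $\wh\pi_v$ with some inner automorphism of $\wh\pi$, then its outer class lies in the closure of the group generated by the Dehn twists about the multicurve.
\end{lemma}

\begin{proof}
Lift a maximal subtree of the dual graph to the Bass--Serre tree, obtaining vertices $\tilde v$ with stabilizers $\pi_v$. Orient the edges. For an edge $e$ from $v$ to $w$, choose a lift $\tilde e$ from $\tilde v$ to $t_e\tilde w$, with $t_e=1$ on the maximal subtree. Let $c_e$ generate the stabilizer of $\tilde e$ in $\pi$.

Say $\theta$ is conjugation by $u_v$ on $\wh\pi_v$. It carries the stabilizers of $\tilde v$ and $t_e\tilde w$ to those of $u_v\tilde v$ and $\theta(t_e)u_w\tilde w$. These two vertices are distinct and are fixed by $\theta(c_e)=u_vc_eu_v^{-1}$, so they are the ends of $u_v\tilde e$. Thus $\theta(t_e)=u_vt_eyu_w^{-1}$ with $y\in\wh\pi_w$. Applying $\theta$ to $t_e^{-1}c_et_e\in\pi_w$ shows that $y$ commutes with this element. By (\ref{malnormal}),
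\[\theta(t_e)=u_v\,c_e^{z_e}\,t_e\,u_w^{-1}\qquad\text{for some }z_e\in\wh\Z.\]
Along the maximal subtree these equations express all the $u_v$ through one of them. So the outer class of $\theta$ is determined by the vector $(z_e)$, by formulas that are continuous in it. For integer vectors they are the usual formulas for products of Dehn twists.
\end{proof}

\subsection{Mapping tori}
We use two theorems on $3$--manifolds. The first is \cite[Theorem 4.3]{WZ19} for closed manifolds. For the version with boundary, which makes no assumption on peripheral subgroups, see \cite[Section 5]{Xu24}.

\begin{theorem}[Wilton--Zalesskii]\label{WZ}
Let $M,M'$ be compact orientable irreducible $3$--manifolds with empty or incompressible toral boundary, neither a closed Sol manifold. Every isomorphism $\wh{\pi_1M}\to\wh{\pi_1M'}$ induces an equivariant isomorphism of the profinite Bass--Serre trees of the JSJ decompositions.
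\end{theorem}

The second combines the two main results of \cite{Xu26}. It is also stated in this form in \cite[Theorem 2.9]{Hou}.

\begin{theorem}[Xu]\label{Xu}
Let $\Pi,\Pi'$ be lattices in $\mathrm{PSL}(2,\CC)$. Every isomorphism $\wh\Pi\to\wh{\Pi'}$ is the completion of an isomorphism $\Pi\to\Pi'$ followed by an inner automorphism.
\end{theorem}

\begin{corollary}\label{one_element}
Let $f\in\Mod(S)$ and $f'\in\Mod(S')$ be nontrivial and pure, and let $\alpha\colon\wh\pi\to\wh{\pi'}$ be an outer isomorphism with $\alpha f=f'\alpha$.
\begin{enumerate}
\item Any representative of $\alpha$ induces an equivariant isomorphism between the profinite trees of $\sigma(f)$ and $\sigma(f')$.
\item If $f$ is pseudo-Anosov, then $\alpha=hf^z$ for some homeomorphism $h\colon S\to S'$ and some $z\in\wh\Z$.
\end{enumerate}
\end{corollary}

\begin{proof}
A representative of $\alpha$ extends to an isomorphism $\wh\pi\rtimes\wh\Z\to\wh{\pi'}\rtimes\wh\Z$ of the completed mapping torus groups that commutes with the projections to $\wh\Z$, as in \cite[Proposition 3.7]{Liu}. The JSJ tori are the suspensions of the reduction curves. The completed JSJ vertex and edge groups meet $\wh\pi$ in the conjugates of the groups $\wh\pi_v$ and $\wh\pi_e$. So (1) follows from Theorem \ref{WZ}.

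In (2), the class $f'$ is pseudo-Anosov by (1), so both mapping tori are hyperbolic. By Theorem \ref{Xu}, the extension is a discrete isomorphism $\varphi$ followed by conjugation by an element with some image $z\in\wh\Z$. Then $\varphi$ commutes with the projections to $\Z$, and it preserves cusp subgroups. Its restriction $\pi\to\pi'$ therefore preserves boundary subgroups, and is induced by a homeomorphism $h$ with $hf=f'h$. We get $\alpha=(f')^zh=hf^z$.
\end{proof}

\section{Conjugation by profinite powers}\label{Sec-powers}

The aim of this section is to show that profinite exponents can be replaced by integers whenever they conjugate discrete outer automorphisms to discrete ones. Throughout, $S$ is connected with $\chi(S)<0$.

\begin{theorem}\label{powers}
Let $\cZ\leq\Out(\pi)$ be finitely generated and abelian, and let $H\leq\Out(\pi)$ be any subgroup. If $a\in\ol\cZ\subset\Out(\wh\pi)$ satisfies $aHa^{-1}\subset\Out(\pi)$, then
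\[a\in\cZ\cdot\ol{C_\cZ(H)},\]
where $C_\cZ(H)$ is the centralizer of $H$ in $\cZ$.
\end{theorem}

The proof needs two lemmas. The first is a form of the linearization of Bass and Lubotzky \cite{BL}.

\begin{lemma}\label{linearize}
There are lattices $\Lambda_k$ and continuous homomorphisms $r_k\colon\Out(\wh\pi)\to\GL(\wh\Lambda_k)$, for $k\geq1$, taking $\Out(\pi)$ into $\GL(\Lambda_k)$, such that:
\begin{enumerate}
\item the kernels of the $r_k$ on $\Out(\pi)$ decrease and have trivial intersection;
\item for $\varphi\in\Out(\pi)$, the eigenvalues of $r_k(\varphi)$ lie in the multiplicative group generated by the eigenvalues of $\varphi$ on $H_1(S;\CC)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L=\bigoplus_jL_j$ be the graded Lie ring of the lower central series of $\pi$. It is torsion-free. It is a free Lie ring if $S$ has boundary, and otherwise has generators $a_1,b_1,\dots,a_g,b_g$ and the single relation $\sum[a_i,b_i]=0$ \cite{Labute}. Let $N_k$ be the largest nilpotent quotient of $\pi$ of class $k$, with rational Malcev Lie algebra $\mathfrak n_k$. Choose a faithful representation $V_k$, defined over $\Q$, of the linear algebraic group $\Aut(\mathfrak n_k)/\exp(\mathrm{ad}\,\mathfrak n_k)$.

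The group $\Aut(\wh\pi)$ acts continuously on $\wh{N_k}$, hence on $\mathfrak n_k\otimes\wh\Z$. So $\Out(\wh\pi)$ acts continuously on $V_k\otimes\wh\Z$, and $\Out(\pi)$ preserves $V_k$. By compactness there is an invariant compact open subgroup. Let $\Lambda_k$ be its intersection with $V_k$. This defines $r_k$. Eigenvalues on $\mathfrak n_k$ are products of eigenvalues on $H_1$, and $V_k$ is a subquotient of a sum of tensor products of $\mathfrak n_k$ and its dual. This proves (2).

For (1), we first note that $L/pL$ has trivial center for each prime $p$. Its enveloping algebra has as a basis all words in the generators or, in the closed case, the words that do not contain $a_1b_1$. There are two generators ($a_2$ and $b_2$ in the closed case) that take basis words to basis words under multiplication on either side. A homogeneous element commuting with such a generator is a multiple of a power of it. So no nonzero element of positive degree commutes with both.

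The kernels clearly decrease. Let $\varphi\in\Aut(\pi)$ represent an element of $\ker r_k$. It acts on $N_k$ as conjugation by an element $u$ of the rational Malcev completion. Suppose that $u$ lies in the $j$th term of the lower central series, with $j<k$. Its class $u_j\in L_j\otimes\Q$ satisfies $[u_j,L_1]\subset L_{j+1}$. Let $n\geq1$ be least with $nu_j\in L_j$. If a prime $p$ divided $n$, then $nu_j$ would be a nonzero central element of $L/pL$. Hence $u_j\in L_j$, and composing $\varphi$ with an inner automorphism moves $u$ into the next term. By induction $\varphi$ is inner on $N_k$.

If this holds for all $k$, then $\varphi$ preserves every conjugacy class of $\pi$, because finite $p$--quotients separate conjugacy classes \cite{Paris}. Therefore $\varphi$ is inner \cite{Grossman}.
\end{proof}

The second lemma is a standard consequence of the following form of Chevalley's theorem: every abelian subgroup of $\GL(n,\Z)$ is closed in the congruence topology. See \cite{Chevalley} and \cite[Chapter 4]{Segal}.

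\begin{lemma}\label{orbit}
Let a finitely generated abelian group $\cZ$ act on a lattice $\Lambda$. If $x\in\Lambda$ and $a\in\wh\cZ$ satisfy $ax\in\Lambda$, then $a\in\cZ\cdot\ol{\mathrm{Stab}_\cZ(x)}$.
\end{lemma}

\begin{proof}
Let $W$ be the intersection of $\Lambda$ with the rational span of $\cZ x$. The image $J$ of $\cZ$ in $\GL(W)$ is $\cZ/\mathrm{Stab}_\cZ(x)$. We have $ax\in\wh W\cap\Lambda=W$, and so $a(yx)=y(ax)\in W$ for all $y\in\cZ$. The matrix of $a$ on $\wh W$ is thus rational. Being invertible over $\wh\Z$, it lies in $\GL(W)$. Since $J$ is congruence closed, this matrix lies in $J$. The finite-index subgroups of $J$ are congruence closed as well, so $\wh J\to\GL(\wh W)$ is injective. Hence the image of $a$ in $\wh J$ belongs to $J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{powers}]
Commuting matrices can be triangularized together. So the eigenvalues of the elements of $\cZ$ on $H_1(S;\CC)$ generate a finitely generated group $\Xi\leq\CC^\times$. Let $m$ be the order of its torsion subgroup. Multiply $a$ by a suitable element of $\cZ$, and replace $\cZ$ by its subgroup of $m$th powers. We may then assume that $\Xi$ is torsion-free.

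Let $C_k$ consist of the $y\in\cZ$ such that $r_k(y)$ commutes with $r_k(H)$. Conjugation by $r_k(y)$ on $\mathrm{End}(\Lambda_k)$ has its eigenvalues in $\Xi$. A matrix commuting with a positive power of $r_k(y)$ therefore commutes with $r_k(y)$, which means that $\cZ/C_k$ is torsion-free. The groups $C_k$ decrease, so they stabilize by a count of ranks. Their intersection is $C_\cZ(H)$. Fix $k$ with $C_k=C_\cZ(H)$.

Choose $x_1,\dots,x_s\in r_k(H)$ with the same rational span as $r_k(H)$. Under conjugation, the vector $x=(x_1,\dots,x_s)$ of the lattice $\mathrm{End}(\Lambda_k)^s$ has stabilizer $C_k$ in $\cZ$. By hypothesis $a$ takes $x$ back into this lattice. Now apply Lemma \ref{orbit} to a preimage of $a$ in $\wh\cZ$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main_irreducible}]
Take one of the two pseudo-Anosov classes, and pass to a power $f$ such that $f$ and $\alpha f\alpha^{-1}$ are pure. By Corollary \ref{one_element}, $\alpha=hf^z$ with $h\in\Mod^\pm(S)$. Thus $f^z$ conjugates $H$ into $\Out(\pi)$. No nonzero power of $f$ commutes with the other class, so Theorem \ref{powers} gives $f^z\in\langle f\rangle$.
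\end{proof}

\section{Profinite equivalence of periodic pieces}\label{Sec-periodic}

We now determine when two finite group actions have isomorphic completions, relative to a given identification of part of their boundaries.

Fix a finite group $G$. A \emph{$G$--surface} is a connected surface $Q$ with $\chi(Q)<0$ and a faithful orientation-preserving action of $G$. Its \emph{singular set} is the finite set of points with nontrivial stabilizer. Remove an invariant family of small open discs around these points to obtain $Q^\circ$, and put $O=Q^\circ/G$. The lifts of the elements of $G$ to the universal cover of $Q$ form a Fuchsian group $\Delta$, which is an extension
\[1\to\pi_Q\to\Delta\to G\to1,\qquad \pi_Q=\pi_1(Q).\]
Since $\wh\pi_Q$ has trivial center, $\wh\Delta$ is the fiber product of $\Aut(\wh\pi_Q)$ and $G$ over $\Out(\wh\pi_Q)$. So the $G$--equivariant outer isomorphisms $\wh\pi_Q\to\wh\pi_{Q'}$ are exactly those induced by isomorphisms $\wh\Delta\to\wh{\Delta'}$ \emph{over $G$}, that is, commuting with the maps to $G$.

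In this section $B\subset\partial Q$ and $B'\subset\partial Q'$ are invariant unions of circles, possibly empty, and $b\colon B\to B'$ is an equivariant homeomorphism. In the universal cover of $Q$ choose boundary lines $\ell_1,\dots,\ell_m$, one over each circle of $B/G$, and lift $b$ to homeomorphisms $b_i\colon\ell_i\to\ell'_i$. Let $d_i$ generate the stabilizer of $\ell_i$ in $\Delta$. Then $b_i$ conjugates $d_i$ to a generator $d'_i$ of the stabilizer of $\ell'_i$, with the same image in $G$. An isomorphism $\Psi\colon\wh\Delta\to\wh{\Delta'}$ over $G$ is \emph{compatible with $b$} if
\begin{equation}\label{compatible}
\Psi(d_i)=u_id'_iu_i^{-1}\quad\text{with }u_i\in\wh\pi_{Q'},\qquad i=1,\dots,m.
\end{equation}
This does not depend on the choices.

\begin{definition}\label{cobordant}
Suppose that $B=\partial Q$ and $B'=\partial Q'$. We call $Q$ and $Q'$ \emph{cobordant relative to $b$} if, for some orientations, $b$ extends to an orientation-preserving equivariant homeomorphism $\partial Q^\circ\to\partial Q'^\circ$ such that the glued surface $Q^\circ\cup-Q'^\circ$ bounds a compact oriented $3$--manifold to which the action extends freely. Equivalently, the $G$--cover of $O\cup-O'$ represents zero in $H_2(G;\Z)$.
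\end{definition}

If $Q$ is closed and oriented, choose an invariant complex structure, making it a smooth projective curve. Applying a field automorphism $\tau$ of $\CC$ to the curve and to the action gives a $G$--surface $Q^\tau$, called a \emph{Galois conjugate} of $Q$. The groups $\wh\pi_Q$ and $\wh\pi_{Q^\tau}$ are the \'etale fundamental groups of isomorphic schemes, so there is a $G$--equivariant outer isomorphism between them. Its \emph{degree}, the unit by which it acts on $H_2(\,\cdot\,;\wh\Z)\cong\wh\Z$, is the cyclotomic character of $\tau$ or its inverse, depending on conventions. Every element of $\wh\Z^\times$ arises as such a degree.

\begin{definition}\label{match}
We say that $Q$ and $Q'$ \emph{match along $b$} if $\chi(Q)=\chi(Q')$ and one of the following holds.
\begin{enumerate}
\item[(M1)] $B\neq\partial Q$, $B'\neq\partial Q'$, and the singular sets are isomorphic $G$--sets.
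\item[(M2)] $B=\partial Q\neq\emptyset$, $B'=\partial Q'$, and $Q,Q'$ are cobordant relative to $b$.
\item[(M3)] $Q$ and $Q'$ are closed, and $Q'$ is cobordant to a Galois conjugate of $Q$.
\end{enumerate}
\end{definition}

In each case the singular sets are isomorphic $G$--sets.

\begin{theorem}\label{periodic}
There is an isomorphism $\wh\Delta\to\wh{\Delta'}$ over $G$ compatible with $b$ if and only if $Q$ and $Q'$ match along $b$.
\end{theorem}

The next lemma gives necessity, and the two after it give sufficiency. Orient $Q$. Choose one lift to the universal cover of each singular orbit, and let $x_1,\dots,x_k\in\Delta$ generate the stabilizers of these lifts, with $x_j$ the positive rotation through $2\pi/n_j$.

\begin{lemma}\label{necessity}
If $\Psi$ is compatible with $b$, then $Q$ and $Q'$ match along $b$. Moreover, if the surfaces are closed and oriented and $\Psi|_{\wh\pi_Q}$ has degree $\mu$, then after renumbering, $\Psi(x_j)$ is conjugate to $(x'_j)^\mu$ for each $j$.
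\end{lemma}

\begin{proof}
The group $\wh\pi_Q$ determines $\chi(Q)$ and whether $Q$ is closed. The conjugacy classes of maximal finite subgroups of $\wh\Delta$ are represented, without repetition, by the groups $\langle x_j\rangle$ \cite[Theorem 5.1]{BCR}. Since $\wh{\Delta'}=\wh\pi_{Q'}\Delta'$, we can choose the $x'_j$ so that
\begin{equation}\label{cone}
\Psi\langle x_j\rangle=w_j\langle x'_j\rangle w_j^{-1}\quad\text{with }w_j\in\wh\pi_{Q'}.
\end{equation}
So the singular sets are isomorphic. When $Q$ has boundary, the circles of $B$ are linearly independent in $H_1(Q;\wh\Z)$ exactly if $B\neq\partial Q$. Hence either (M1) holds, or $B=\partial Q$ and $B'=\partial Q'$. Assume the latter, and take the $d_i$ positive for the boundary orientation.

Let $\cC$ be the family of subgroups $\langle d_i\rangle$ and $\langle x_j\rangle$. A classifying space for $\Delta$ is obtained from $O$ by attaching classifying spaces of the groups $\langle x_j\rangle$ along the small circles. By excision,
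\[H_2(\Delta,\cC;\Z)=H_2(O,\partial O;\Z)=\Z[O],\qquad\partial[O]=(d_1,\dots,d_m,x_1,\dots,x_k).\]
Fuchsian and cyclic groups are good in the sense of Serre \cite{GJZ}. By the five lemma, the homology of the completed pair \cite{Wilkes_rel} is obtained by tensoring with $\wh\Z$. The map $\Psi$, with the conjugators in (\ref{compatible}) and (\ref{cone}), is an isomorphism of completed pairs. So $\Psi_*[O]=\mu[O']$ for some $\mu\in\wh\Z^\times$, and taking boundaries gives $\Psi(x_j)=w_j(x'_j)^\mu w_j^{-1}$.

If $B\neq\emptyset$, taking boundaries also shows that $\mu$ equals the sign of $b$ on every circle. Orient $Q'$ so that $\mu=1$. If $Q$ is closed, then $[Q]$ maps to $|G|[O]$, so $\mu$ is the degree. This proves the last assertion. After replacing $Q$ by a Galois conjugate and composing isomorphisms, we may assume $\mu=1$ in the closed case as well.

Now $x_j$ and $x'_j$ have the same image in $G$. Extend $b$ equivariantly over the small circles, preserving orientation, so that the circle around the chosen fixed point of $x_j$ goes to that of $x'_j$. Let $\cC_G$ be the family of images in $G$ of the members of $\cC$. It is also the image of $\cC'$. All our conjugators are trivial in $G$, so the isomorphism of pairs commutes with the maps to $(G,\cC_G)$. Thus $[O]$ and $[O']$ have the same image in $H_2(G,\cC_G;\Z)$. The difference of these images is the image of the class of $O\cup-O'$ in $H_2(G;\Z)$. Since cyclic groups have trivial $H_2$, the map $H_2(G;\Z)\to H_2(G,\cC_G;\Z)$ is injective, and that class vanishes.
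\end{proof}

For the converse we use the familiar device of recognizing a profinite group by counting homomorphisms. A \emph{test} consists of a surjection $E\to G$ of finite groups, with kernel $N$, and subsets $X_1,\dots,X_m\subset E$ invariant under conjugation by $N$, with $X_i$ lying over the image of $d_i$. A \emph{solution} for $Q$ is a homomorphism $\Delta\to E$ over $G$ taking each $d_i$ into $X_i$. Solutions for $Q'$ are defined using $\Delta'$ and the $d'_i$.

\begin{lemma}\label{counts_suffice}
If every test has equally many solutions for $Q$ and for $Q'$, then there is an isomorphism over $G$ compatible with $b$.
\end{lemma}

\begin{proof}
A solution with image $E_1\leq E$ is a surjective solution of the test $(E_1,X_i\cap E_1)$. By induction on $|E|$, the numbers of surjective solutions agree. Take $E=\Delta'/U$, where $U\leq\pi_{Q'}$ is normal of finite index in $\Delta'$, and let $X_i$ be the $N$--conjugacy class of $d'_iU$. This test has a surjective solution for $Q'$, hence also for $Q$. As $U$ shrinks, the surjective solutions for $Q$ form an inverse system of nonempty finite sets. A point of its limit is a surjection $\Psi\colon\wh\Delta\to\wh{\Delta'}$ over $G$, which satisfies (\ref{compatible}) by compactness. By symmetry there is a surjection in the other direction. Finitely generated profinite groups are Hopfian, so $\Psi$ is an isomorphism.
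\end{proof}

\begin{lemma}\label{counts_agree}
Suppose that $\chi(Q)=\chi(Q')$, and that either {\rm(M1)} holds or $Q$ and $Q'$ are cobordant relative to $b$. Then every test has equally many solutions for $Q$ and for $Q'$.
\end{lemma}

\begin{proof}
Under (M1), the group $\Delta$ is the free product of a free group of some rank $r$ with conjugates of all the groups $\langle d_i\rangle$ and $\langle x_j\rangle$. The rank is determined by
\[\chi(Q)/|G|=1-r-m-\textstyle\sum_j(1-1/n_j).\]
The number of solutions is $|N|^r\prod_i|X_i|\prod_js_j$, where $s_j$ counts the homomorphic sections of $E\to G$ over the image of $\langle x_j\rangle$. Each $s_j$ depends only on the conjugacy class of that image. So the count is the same for $Q'$.

Suppose now that the surfaces are cobordant. Let $O_t$ be obtained from $O$ by replacing a disc $D$ with a one-holed surface of genus $t$, over which the $G$--cover is extended trivially. Define $O'_t$ likewise. We claim that for all large $t$, the covers of $O_t$ and $O'_t$ are equivariantly homeomorphic by a map extending the boundary identification.

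By hypothesis there is a connected oriented cobordism from $O$ to $O'$, a product along the boundary, over which the covers extend. Give it a handle decomposition with only $1$--handles and $2$--handles. The monodromy of $O$ maps onto $G$. By sliding one foot of each $1$--handle around a loop in $O$, we can therefore make the monodromy through that handle trivial. The middle level, with its cover, is then $O_s$ for some $s$. Viewed from the other end it is $O'_{s'}$, and $s=s'$ because $\chi(O)=\chi(O')$. This proves the claim for all $t\geq s$.

Let $z_t$ count the homomorphisms $\pi_1(O_t)\to E$ over $G$ that take the boundary loop $d_i$ into $X_i$ and kill the $n_j$th power of the boundary loop $x_j$, for all $i$ and $j$. Then $z_0$ is the number of solutions for $Q$. The claim gives $z_t=z'_t$ for $t\geq s$. Indeed, an equivariant homeomorphism extending $b$ induces an isomorphism over $G$ that takes $d_i$ to a conjugate of $d'_i$ by an element with trivial monodromy.

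In the group algebra $\CC[N]$, put
\[\omega=\sum_\varphi\varphi(\partial D),\qquad\kappa=\sum_{y_1,y_2\in N}[y_1,y_2],\]
where $\varphi$ runs over the homomorphisms $\pi_1(O\setminus\mathrm{int}\,D)\to E$ over $G$ that satisfy the same boundary conditions. The element $\kappa$ is central and is invariant under inversion of group elements. By van Kampen's theorem, $z_t$ is the coefficient of $1$ in $\omega\kappa^t$, for every $t\geq0$. By the formula of Frobenius, $\kappa$ acts on an irreducible representation of dimension $d$ as the scalar $(|N|/d)^2$. So $\kappa$ is invertible, and $1$ is a finite linear combination $\sum_{t\geq s}\lambda_t\kappa^t$. Therefore
\[z_0=\sum_{t\geq s}\lambda_tz_t=\sum_{t\geq s}\lambda_tz'_t=z'_0.\qedhere\]
\end{proof}

Lemmas \ref{counts_suffice} and \ref{counts_agree} produce the required isomorphism in cases (M1) and (M2). In case (M3), compose the isomorphism that they produce with the one coming from Galois conjugation. Together with Lemma \ref{necessity}, this establishes Theorem \ref{periodic}.

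\section{Classification up to procongruent conjugacy}\label{Sec-classification}

With the notation of Section \ref{Sec-actions}, Theorem \ref{main_classification} takes the following precise form.

\begin{theorem}\label{classification}
Two actions $(S,\rho)$ and $(S',\rho')$ are procongruently conjugate if and only if there are a homeomorphism $h\colon A\to A'$ and a bijection $v\mapsto v'$ between the periodic pieces such that:
\begin{enumerate}
\item $h(B_v)=B'_{v'}$ for every $v$, the restriction $b=h|_B$ is $\Gamma$--equivariant, and $G_v$ and $G_{v'}$ are the same quotient of $\Gamma_v=\Gamma_{v'}$;
\item $h\rho_A(\gamma)$ is isotopic to $\rho'_{A'}(\gamma)h$ relative to $B$, for every $\gamma\in\Gamma$;
\item the $G_v$--surfaces $v$ and $v'$ match along $b$, for every $v$.
\end{enumerate}
\end{theorem}

Procongruently conjugate actions have the same kernel. If either image is finite, the statement is therefore Theorem \ref{periodic} with $B=\emptyset$. From now on both images are infinite.

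Whenever $h$ satisfies (1), let $\rho_h(\gamma)\in\Mod^\pm(S)$ be the class of the homeomorphism given by $h^{-1}\rho'_{A'}(\gamma)h$ on $A$ and by $\gamma$ on $P$. By the end of Section \ref{Sec-actions}, condition (2) says exactly that $\rho_h=\rho$.

\begin{lemma}\label{gluing}
Suppose that $h$ satisfies {\rm(1)}. For one periodic piece $v$ in each $\Gamma$--orbit, let $\Psi_v$ be an isomorphism over $G_v$ compatible with $b$. Then there is an outer isomorphism $\alpha_h\colon\wh\pi\to\wh{\pi'}$ such that
\[\alpha_h\rho_h(\gamma)=\rho'(\gamma)\alpha_h\qquad\text{for all }\gamma\in\Gamma.\]
Up to conjugation, it is induced by $h$ on the group of each pseudo-Anosov piece, and equals $\rho'(\gamma)\Psi_v\rho(\gamma)^{-1}$ on the group of the periodic piece $\gamma v$.
\end{lemma}

\begin{proof}
If $P$ is empty, take $\alpha_h=h$. Otherwise $B$ meets every component of $A$ and of $P$. For $X$ equal to $S$, $A$, $P$ or a periodic piece, let $\Pi(X)$ be the groupoid of homotopy classes of paths in $X$ with both ends in $B$. Each nonempty set of morphisms is a torsor under a fundamental group. Completing these torsors gives a groupoid $\wh\Pi(X)$ with the same objects.

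Fix a representative piece $v$, and use the notation of Section \ref{Sec-periodic} with $Q=v$. Put $\Omega=\bigsqcup_i\wh\Delta\times_{\langle d_i\rangle}\ell_i$. The group $\wh\pi_v$ acts freely on this set with quotient $B_v$, and
\[\wh\Pi(v)=(\Omega\times\Omega)/\wh\pi_v,\]
with $G_v=\wh\Delta/\wh\pi_v$ acting diagonally. By (\ref{compatible}), the rule
\[[y,p]\longmapsto[\Psi_v(y)u_i,\ b_i(p)],\qquad y\in\wh\Delta,\ p\in\ell_i,\]
is a well defined $\Psi_v$--equivariant bijection $\Omega\to\Omega'$. It covers $b$, because $u_i\in\wh\pi_{v'}$. So it gives a $G_v$--equivariant isomorphism $\wh\Pi(v)\to\wh\Pi(v')$ that induces $\Psi_v$ on loops and agrees with $b$ on paths in $B_v$. Transporting these isomorphisms by $\Gamma$, we get a $\Gamma$--equivariant isomorphism $\wh\Pi(P)\to\wh\Pi(P')$.

By van Kampen's theorem, a functor from $\Pi(S)$ to a finite group is a pair of functors on $\Pi(A)$ and $\Pi(P)$ that agree on paths in $B$. Passing to inverse limits, $\wh\Pi(S)$ has the same property for continuous functors to profinite groups, and hence for continuous functors to the connected groupoid $\wh\Pi(S')$. The isomorphism just constructed and the isomorphism $\wh\Pi(A)\to\wh\Pi(A')$ given by $h$ therefore glue to an isomorphism $\wh\Pi(S)\to\wh\Pi(S')$. It intertwines our representatives of $\rho_h(\gamma)$ and $\rho'(\gamma)$, since it does so on both parts. Let $\alpha_h$ be its restriction to the loops at one point.
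\end{proof}

Theorem \ref{periodic} and Lemma \ref{gluing} show that conditions (1)--(3) are sufficient. For the converse, let $\alpha$ be a procongruent conjugacy. Choose $\gamma_0\in\Gamma$ such that $f=\rho(\gamma_0)$ is full and $f'=\rho'(\gamma_0)$ is pure. Both are nontrivial. Corollary \ref{one_element} gives an isomorphism between the profinite trees of $\sigma(f)$ and $\sigma(f')$. It induces bijections of the pieces, of the annuli, and of the ends of the annuli, which we indicate by primes. Since vertex groups are self-normalizing, $\alpha$ restricts to well defined outer isomorphisms $\alpha_v\colon\wh\pi_v\to\wh\pi_{v'}$.

\begin{lemma}\label{pieces}
The element $f'$ is full. The bijection of pieces is $\Gamma$--equivariant and preserves their types, and
\begin{equation}\label{equivariance}
\alpha_{\gamma v}\,\rho(\gamma)=\rho'(\gamma)\,\alpha_v\qquad\text{for all $\gamma$ and $v$.}
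\end{equation}
If $v$ is pseudo-Anosov, then $\alpha_v=h_v(f|_v)^{z_v}$ for a homeomorphism $h_v\colon v\to v'$ and some $z_v\in\wh\Z$. If $c\subset\partial v$ is an end of an annulus, for any piece $v$, then $\alpha_v$ takes the conjugacy class of $c$ to that of $c'$ or of its inverse.
\end{lemma}

\begin{proof}
Each $\rho'(\gamma)=\alpha\rho(\gamma)\alpha^{-1}$ permutes the conjugacy classes of the completed edge groups of $\sigma(f')$. By (\ref{malnormal}), it preserves the multicurve $\sigma(f')$. Restricting $\alpha\rho(\gamma)=\rho'(\gamma)\alpha$ to vertex groups gives the equivariance of $v\mapsto v'$ and (\ref{equivariance}). So $\Gamma_v$ has the same kernel in $\Mod(v)$ as in $\Mod(v')$. It follows that $f'$ is full and that types are preserved. The formula for a pseudo-Anosov piece is Corollary \ref{one_element}(2).

In any case $\alpha_v(c)$ is conjugate to $(c')^\lambda$ for some $\lambda\in\wh\Z^\times$. By (\ref{malnormal}), $\lambda$ is the same at both ends of an annulus if these are oriented in parallel. If one end lies on a pseudo-Anosov piece, then $\lambda=\pm1$ by the formula just proved.

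Otherwise we compare twisting numbers, as in \cite{Wilkes,Liu}. Lift the annulus to an edge of the tree, with stabilizer generated by $c$. For each of its two vertices, $f$ has a unique representative in $\Aut(\wh\pi)$ that fixes the vertex stabilizer pointwise. These representatives differ by conjugation by $c^n$, where $\pm n$ is the twisting number of $f$ along the annulus. Here $n\neq0$, since the curve belongs to $\sigma(f)$. The same description at the image edge gives an integer $n'$, and uniqueness forces $\lambda n=\pm n'$. As $\lambda$ is a unit, $|n|=|n'|$ and $\lambda=\pm1$.
\end{proof}

\begin{lemma}\label{boundary_map}
For each periodic piece $v$ there is a $G_v$--equivariant homeomorphism $b\colon B_v\to B'_{v'}$, acting on oriented circles as $\alpha_v$ does, such that $\alpha_v$ extends to an isomorphism $\Psi_v$ over $G_v$ compatible with $b$.
\end{lemma}

\begin{proof}
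By (\ref{equivariance}), a representative of $\alpha_v$ extends to an isomorphism $\Psi_v\colon\wh\Delta\to\wh{\Delta'}$ over $G_v$. The correspondence of circles is equivariant, so corresponding circles have the same stabilizer in $G_v$. Choose $\ell_i$ and $d_i$ as in Section \ref{Sec-periodic}, and any line $\ell'_i$ over the corresponding circle of $v'$. Let $n$ be the order of the common stabilizer. Then $d_i^n$ represents the circle. By Lemma \ref{pieces}, there are a generator $d'_i$ of the stabilizer of $\ell'_i$ and an element $u_i\in\wh\pi_{v'}$ with $\Psi_v(d_i^n)=u_i(d'_i)^nu_i^{-1}$.

The element $y=u_i^{-1}\Psi_v(d_i)u_i$ lies in $\langle d'_i\rangle\wh\pi_{v'}$ and commutes with $(d'_i)^n$. By (\ref{malnormal}) it lies in $\ol{\langle d'_i\rangle}\cong\wh\Z$. Since $y^n=(d'_i)^n$, we get $y=d'_i$. In particular $d_i$ and $d'_i$ have the same image in $G_v$. Choose homeomorphisms $\ell_i\to\ell'_i$ that conjugate $d_i$ to $d'_i$. They descend to the circles and extend equivariantly to the required map.
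\end{proof}

We can now finish the proof of Theorem \ref{classification}. Apply Lemma \ref{boundary_map} to one periodic piece in each orbit, and transport by $\Gamma$. This gives an equivariant homeomorphism $b\colon B\to B'$, along which corresponding periodic pieces match by Theorem \ref{periodic}.

Define $h$ to be $b$ on $B$, and $h_v$ on each pseudo-Anosov piece $v$. Consider an annulus $e$ with oriented core $c$. Its two ends are mapped to the two ends of $e'$, and both maps take $c$ to the generator of $\pi_1(e')$ that is conjugate to $\alpha(c)$. So $h$ extends across the annuli to a homeomorphism $A\to A'$ satisfying (1) and (3). Let $\alpha_h$ be given by Lemma \ref{gluing}.

It remains to correct $h$ so that (2) holds. For each pseudo-Anosov piece $v$, let $f_v\in\Mod(S)$ be supported in $v$ and induce $f|_v$ there. The classes $f_v$ and the Dehn twists about the annuli generate a finitely generated abelian group $\cZ$, whose elements are supported in $A$. By (\ref{equivariance}) and Lemmas \ref{gluing} and \ref{pieces}, the isomorphisms $\alpha$ and $\alpha_h\prod_vf_v^{z_v}$ agree up to conjugation on every vertex group. Lemma \ref{twists} then gives
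\[\alpha=\alpha_h\,a\qquad\text{for some }a\in\ol\cZ.\]
Consequently
\[a\rho(\gamma)a^{-1}=\alpha_h^{-1}\rho'(\gamma)\alpha_h=\rho_h(\gamma)\in\Out(\pi)\qquad\text{for all }\gamma\in\Gamma.\]
By Theorem \ref{powers}, there is $a_0\in\cZ$ with $a_0\rho(\gamma)a_0^{-1}=\rho_h(\gamma)$ for all $\gamma$. Represent $a_0$ by a homeomorphism that is the identity on $P$. Then $ha_0|_A$ still restricts to $b$, and $\rho_{ha_0}=a_0^{-1}\rho_ha_0=\rho$. This map satisfies all three conditions, and Theorem \ref{classification} is proved.

\section{Uniform almost rigidity}\label{Sec-bound}

It remains to count the possibilities left by the classification.

\subsection{Arbitrary groups}
The following is the upper bound of Theorem \ref{main_bound}, with no attempt at a good constant.

\begin{theorem}
For any action $(S,\rho)$, the homomorphisms $\Gamma\to\Mod(S)$ procongruently conjugate to $\rho$ form at most $2^{341|\chi(S)|}$ conjugacy classes.
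\end{theorem}

\begin{proof}
By Theorem \ref{classification}, such a homomorphism is determined up to conjugacy in $\Mod^\pm(S)$ by the following data. For one periodic piece $Q=v$ in each orbit, with group $G=G_v$, we need a $G$--surface $Q'$ and an equivariant embedding $b\colon B_v\to\partial Q'$ along which the two surfaces match, up to equivariant homeomorphism of $Q'$.

Let $B_v/G$ have $m$ circles, and let $Q$ have $k$ singular orbits, with stabilizers of orders $n_j$. Suppose that $Q'/G$ has genus $g'$ and $m+m'$ boundary circles, and put $s=2g'+m+m'+k$. By the Riemann--Hurwitz formula,
\[\frac{|\chi(Q)|}{|G|}=2g'-2+m+m'+\sum_j\Bigl(1-\frac1{n_j}\Bigr)\geq\frac s2-2.\]
The left side is at least $1/42$. Hence $s\leq s_0$, where $s_0=170|\chi(Q)|/|G|$. The formula also determines $m'$ from $g'$.

The surface $O'$, with its $k$ small circles and the embedding of $B_v/G$, is thus determined by $g'$ and by $m$ orientation signs. This leaves at most $4^{s_0}$ possibilities. Choose a base point on each circle of $B_v/G$, or a single base point if $m=0$. The fundamental groupoid of $O'$ on these points has at most $2s_0$ generators, and their monodromies determine the $G$--cover together with $b$. Since $2|G|\leq2^{|G|}$, the number of pairs $(Q',b)$ is at most
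\[4^{s_0}|G|^{2s_0}\leq2^{2s_0|G|}=2^{340|\chi(Q)|}.\]
The numbers $|\chi(Q)|$ sum to at most $|\chi(S)|$, and passing from $\Mod^\pm(S)$ to $\Mod(S)$ costs a factor of at most $2$.
\end{proof}

\begin{remark}\label{torus}
Let $S$ be the torus. A homomorphism with abelian image in $\mathrm{SL}(2,\Z)$ has image generated by one matrix and possibly $-1$, so finiteness follows from \cite[Example 3.8]{Liu}. If the image is nonabelian, only scalars commute with it. The intertwiners over $\wh\Z$ are then the multiples of a given conjugator, so a generator of the group of integral intertwiners lies in $\GL(2,\Z)$. Thus finiteness holds for every $\Gamma$. There is no uniform bound: the invertible ideal classes of the quadratic order of discriminant $t^2-4$ give pairwise nonconjugate matrices of trace $t$ that are conjugate over $\wh\Z$, and their number is unbounded by Siegel's theorem. Compare \cite{Funar}.
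\end{remark}

\subsection{Single mapping classes}
For cyclic groups, the replacements allowed by (M2) change nothing. This is a relative form of Nielsen's classification of periodic maps \cite{Nielsen}.

\begin{lemma}\label{cyclic}
Let $G=\Z/n$, and let $Q,Q'$ be oriented $G$--surfaces with $\chi(Q)=\chi(Q')$. Every orientation-preserving equivariant homeomorphism $\partial Q^\circ\to\partial Q'^\circ$ that takes $\partial Q$ onto $\partial Q'$ extends to an orientation-preserving equivariant homeomorphism $Q\to Q'$.
\end{lemma}

\begin{proof}
The map extends over the small discs by coning. The surfaces $O$ and $O'$ have the same genus. If it is positive, each has a system of disjoint curves with connected planar complement and with monodromies $1,0,\dots,0$. To find one, change a geometric symplectic basis so that only its first curve can have nonzero monodromy, slide the dual curve over boundary circles until the monodromies of the pair generate $G$, and apply $\mathrm{SL}(2,\Z)$ to this pair. Extend the given map equivariantly over the preimages of these curves, and cut along them. The covers remain connected, so we may assume that $O=O'$ is planar and that the map covers the identity of $\partial O$.

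The two covers have the same vector $c=(c_1,\dots,c_l)\in G^l$ of boundary monodromies, so they are isomorphic. The given map differs from the restriction of an isomorphism by a vector $r\in G^l$ of deck transformations. Let $\mathbf 1_I$ be the indicator vector of a set $I$ of boundary circles. The Dehn twist about a curve enclosing $I$ has an equivariant lift that acts on the boundary by the vector $\pm\mathbf 1_I\mathbf 1_I^{\mathsf T}c$. The matrices $\mathbf 1_I\mathbf 1_I^{\mathsf T}$ generate the additive group of symmetric matrices, so we can realize $Mc$ for every symmetric $M$. The $c_i$ generate $G$, so $w^{\mathsf T}c=1$ for some $w$. Then $M=rw^{\mathsf T}+wr^{\mathsf T}-(r^{\mathsf T}c)ww^{\mathsf T}$ satisfies $Mc=r$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main_cyclic}]
Take $\Gamma=\Z$, so that all the groups $G_v$ are cyclic. Suppose that $f$ has infinite order and is procongruently conjugate to $f'$. As $S$ is closed, all periodic pieces fall under (M2). By Lemma \ref{cyclic}, the map $h$ of Theorem \ref{classification} extends equivariantly over one periodic piece in each orbit, hence over $P$. The result conjugates $f$ to $f'$. The converse is clear.

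Suppose that $f$ has order $n$, so that $S$ is a $\Z/n$--surface. By Lemma \ref{cyclic}, the conjugacy class of $f$ is determined by the multiset of images of the $x_j$ in $\Z/n$. Passing to $f^\mu$, for a unit $\mu$, multiplies this multiset by $\mu^{-1}$. By Lemma \ref{necessity}, a procongruent conjugacy of degree $\mu$ has the same effect, so it takes $f$ to a conjugate of $f^\mu$. Galois conjugation realizes every degree. This proves the second assertion.

For $n>1$, let the quotient have genus $g'$ and $k$ cone points. Each primitive $n$th root of unity is an eigenvalue of $f$ on $H_1(S;\CC)$, with multiplicity $2g'-2+k>0$. So $\langle f\rangle$ has at most $2g$ generators, and the bound follows.

Finally, let $p=2g+1$ be prime and $\zeta=e^{2\pi i/p}$. Consider $f(x,y)=(\zeta x,y)$ on the curve $y^2=x^p-1$, which has genus $g$. For $1\leq j\leq2g$, the map $f^j$ has three fixed points, with rotations $\zeta^j,\zeta^j,\zeta^{gj}$. These $2g$ classes are pairwise nonconjugate.
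\end{proof}

\appendix

\section{Large procongruent conjugacy classes}\label{Sec-examples}

The two examples below prove the last assertion of Theorem \ref{main_bound}.

\begin{example}
Let $S$ have genus $g$ and one boundary circle. Choose a free basis $a_1,b_1,\dots,a_g,b_g$ of $\pi$ and disjoint curves whose Dehn twists $T_i$ act by $b_i\mapsto b_ia_i$, fixing the other generators. The automorphism that inverts $a_i$ conjugates $T_i$ to its inverse and commutes with the other twists. So the $2^g$ classes $\prod_iT_i^{\pm i}$ are conjugate in $\Out(\pi)$, hence procongruently conjugate. Their twisting numbers distinguish them up to conjugacy in $\Mod(S)$. Here $|\chi(S)|=2g-1$.
\end{example}

\begin{example}
Let $G$ be the group of order $21$ consisting of the maps $z\mapsto2^iz+w$ of $\mathbb F_7$. Its Sylow subgroups are cyclic, so $H_2(G;\Z)=0$. Put $x(z)=2z$ and $y_\pm(z)=2z\pm1$. Both pairs $(x,y_\pm)$ generate $G$. They are not conjugate, because the centralizer of $x$ is $\langle x\rangle$ and $-1$ is not a power of $2$ in $\mathbb F_7$.

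These pairs define nonisomorphic connected $G$--covers $Q_\pm$ of an oriented pair of pants. All the boundary monodromies $x$, $y_\pm$, $(xy_\pm)^{-1}$ have multiplier $2$, so they are conjugate in $G$. Hence $\partial Q_+$ and $\partial Q_-$ can be identified equivariantly over the boundary of the pants, and $Q_+$ and $Q_-$ match by (M2).

Cut a closed surface of genus $r\geq2$ into $2r-2$ pairs of pants, colored black and white so that each curve bounds one of each color. Cover the black pants by $Q_+$ and the white ones by its mirror image, and glue equivariantly. This gives a closed $G$--surface $S$ with $|\chi(S)|=21(2r-2)$. Number the curves from $1$ to $3r-3$, and let $t\in\Mod(S)$ twist $j$ times about every lift of the $j$th curve. It commutes with $G$, so $\Gamma=G\times\Z$ acts. The periodic pieces are the $2r-2$ covers of pants, each with group $G$.

Replace $Q_+$ by $Q_-$ on any set of pieces. By Theorem \ref{classification}, the resulting actions are procongruently conjugate. An orientation-preserving conjugacy between two of them preserves the numbering of the curves, by the twisting numbers. It preserves the colors, since the boundary multipliers are $2$ on black pieces and $4$ on white ones. After an isotopy, it is thus an equivariant map of each piece that covers a homeomorphism of the pants preserving its orientation and each boundary circle. Such a homeomorphism is isotopic to the identity, so the two covers are isomorphic. The actions are therefore pairwise nonconjugate, and there are $2^{|\chi(S)|/21}$ of them.
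\end{example}

\end{document}
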